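# Tor-rigidity, the dimension inequality and positivity fail over complete intersections of codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a module of projective dimension two over a complete intersection of two quadrics that is not Tor-rigid. This answers a long-standing question. We also show that the Peskine–Szpiro dimension inequality fails over complete intersections of every codimension $c\ge2$, and that in equal characteristic the largest possible excess is exactly $c-1$. Finally, over a normal complete intersection of dimension four, we construct two modules of finite projective dimension that intersect properly with multiplicity $-2$.

## 1. Introduction

Throughout, $(R,\mathfrak m)$ is a noetherian local ring, and modules are finitely generated unless they are injective hulls or localizations. For a field $k$, the ring $k[\dots]_{\rm loc}$ is a polynomial ring localized at the origin. If $\operatorname{pd}M$ or $\operatorname{pd}N$ is finite and $M\otimes N$ has finite length, put
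$$\chi(M,N)=\sum_i(-1)^i\ell(\operatorname{Tor}^R_i(M,N)).$$

### What was known

**Rigidity.** Peskine and Szpiro [PS] conjectured that if $\operatorname{pd}M<\infty$ and $\operatorname{Tor}_i(M,N)=0$, then $\operatorname{Tor}_j(M,N)=0$ for all $j\ge i$. This holds over regular local rings [Au, Li] and over hypersurfaces containing a field [Li]. Heitmann [He] disproved it over a generically constructed ring. Whether it holds over complete intersections is described in [CT] as a long-standing open problem. Bergh [Be] records as open, over arbitrary local rings, the case where both modules have finite projective dimension.

**The dimension inequality.** Peskine and Szpiro also conjectured that $\dim M+\dim N\le\dim R$ whenever $\operatorname{pd}M<\infty$ and $M\otimes N$ is nonzero of finite length. Hochster [Ho] proved this for hypersurfaces containing a field. Ma [Ma] recently disproved it over a reducible, non-Gorenstein ring. KC [KC] then gave a counterexample over a reducible Gorenstein ring, and one over a reducible Cohen–Macaulay ring in which both modules have finite projective dimension.

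**Multiplicities.** Suppose both modules have finite projective dimension. Over a complete intersection, Roberts [Ro] and Gillet–Soulé [GS] proved that $\chi(M,N)=0$ if $\dim M+\dim N<\dim R$. The companion positivity statement is that $\chi(M,N)>0$ if $\dim M+\dim N=\dim R$. Over rings obtained by gluing, KC [KC] found pairs with $\chi=0$ and $\dim M+\dim N=\dim R$, and pairs with $\chi<0$ and $\dim M+\dim N<\dim R$. In the earlier negative example of [DHM], only one module has finite projective dimension.

To my knowledge, rigidity, the dimension inequality and positivity all remained open for complete intersections.

### What is new

**Theorem A.** *Let $k$ be any field and*
$$R=k[x_1,\dots,x_4,y_1,\dots,y_4,z_1,\dots,z_4]_{\rm loc}\Big/\Big(\sum x_iy_i,\ \sum x_iz_i\Big).$$
*There are a module $M$ with a resolution $0\to R\to R^4\to R^8\to M\to0$ and a module $N$ of finite length such that*
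$$\operatorname{Tor}_1^R(M,N)=0,\qquad \operatorname{Tor}^R_2(M,N)\cong k^6 .$$
*The same two formulas hold with $N$ replaced by a suitable module of finite projective dimension.*

**Theorem B.** *Let $k$ be any field and $n\ge c\ge2$. Then*
$$R=k[x_1,\dots,x_n,y_1,\dots,y_{n+c-1}]_{\rm loc}\Big/\Big(\sum_{i=1}^nx_iy_{i+a-1}:\ 1\le a\le c\Big)$$
*is a complete intersection of codimension $c$ and dimension $2n-1$. It is factorial if $n\ge c+2$.*

1. *There is a module $M$ of finite projective dimension such that $M\otimes R/(x)$ has finite length and*
$$\dim M+\dim R/(x)=\dim R+c-1.$$
2. *If $n\ge 2c-2$, there is also a module $N$ of finite projective dimension such that $M\otimes N$ has finite length and $\dim M+\dim N=\dim R+c-2$.*

*No complete intersection of codimension $c$ containing a field admits an excess larger than that in (1).*

**Theorem C.** *Let $\operatorname{char}k\neq2$ and*
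$$R=k[x_1,x_2,x_3,y_1,y_2,y_3]_{\rm loc}/(x_1y_1-x_2y_2,\ x_2y_2-x_3y_3),$$
*a normal complete intersection of dimension $4$. There are modules $M,N$ of finite projective dimension such that $M\otimes N$ has finite length,*
$$\dim M=\dim N=2,\qquad\text{and}\qquad\chi(M,N)=-2.$$

By [Li] and [Ho], codimension two is the least possible for the failure of rigidity or of the dimension inequality over a complete intersection containing a field. I make no such claim for Theorem C. Serre's positivity conjecture for ramified regular rings is not addressed here.

### Method

Krishnamoorthy and Sane [KS] compare Koszul complexes with Tate resolutions. Building on [FH, SS], they use the comparison to construct *strong reducers*. These are maps from modules of finite projective dimension with prescribed support that remove the lowest homology of a complex. Their purpose is to prove derived equivalences.

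We apply reducers, and a dual version of them, to complexes whose support is larger than that of the reducers. Together with Thomason's extension theorem, this turns a relation in K-theory into a module of finite projective dimension with controlled support (Theorem 3.1). Theorems B and C follow. The use of Thomason's theorem to construct modules is due, in the finite length case, to Roberts and Srinivas [RS].

Theorem A needs only the Koszul–Tate comparison in low degrees. We build a module whose first Koszul homology is entirely killed by the two extra generators of the Tate complex.

## 2. Proof of Theorem A

The two equations of $R$ are distinct irreducible quadrics, so $R$ is a complete intersection of codimension $2$ and dimension $10$. Since $\dim R/(x)=8$, the ideal $(x)=(x_1,\dots,x_4)$ has grade $2$.

### The module $M$

Consider the beginning of the Tate complex on $x$:
$$T:\qquad R^8=\Lambda^2R^4\oplus R^2\xrightarrow{\ d_2\ }R^4\xrightarrow{\ d_1\ }R .$$
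Here $d_1=(x_1,\dots,x_4)$. The map $d_2$ is the Koszul differential on $\Lambda^2R^4$, and it sends the two basis vectors of $R^2$ to $(y_1,\dots,y_4)$ and $(z_1,\dots,z_4)$. The equations of $R$ give $d_1d_2=0$.

Let $F$ be the dual complex $0\to R\to R^4\to R^8\to 0$, placed in degrees $2,1,0$. As $(x)$ has grade $2$, the Koszul cohomology modules $H^0(x;R)$ and $H^1(x;R)$ vanish. The first vanishing says that $d_1^*$ is injective. Every element of $\ker d_2^*$ is a Koszul cocycle, so the second gives $\ker d_2^*=\operatorname{im}d_1^*$. Thus $F$ is a free resolution of
$$M=\operatorname{coker}d_2^* .$$

### The module $N$

Let $P=k[x_1,\dots,x_4]_{\rm loc}$. Write $B_p(w_1,\dots,w_4)$ for the $p\times(p+3)$ matrix whose $i$-th row has $w_1,\dots,w_4$ in columns $i,\dots,i+3$ and zeros elsewhere. Over a field this matrix has rank $p$ unless all $w_j$ vanish: the first nonzero $w_j$ fills the diagonal of a triangular $p\times p$ submatrix.

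Consequently
$$\Phi=B_9(x_1,\dots,x_4):P^{12}\to P^9$$
has a cokernel of finite length. Fix $e\ge1$ such that every $x_i^e$ kills this cokernel, and put
$$\Psi=B_6(x_1^e,\dots,x_4^e):P^9\to P^6,\qquad \Omega=\Psi\Phi(P^{12}),\qquad C=P^6/\Omega .$$
Both $\Phi$ and $\Psi$ are surjective at every nonmaximal prime of $P$. So $C$ has finite length. Also $C/(x)C=k^6$.

Split $\Phi$ into two blocks of six columns:
$$\Phi=\Big(\sum x_iA_i\ \Big|\ \sum x_iA_i'\Big),$$
where $A_i,A_i'$ are $9\times6$ matrices over $k$.

**Lemma 2.1.** *Letting $y_i$ act as $\Psi A_i$ and $z_i$ as $\Psi A'_i$ makes $C$ an $R$-module.*

*Proof.* For any $9\times 6$ matrix $A$ over $k$, the entries of $A\Psi$ lie in $(x_1^e,\dots,x_4^e)$. Hence $A\Psi(P^9)\subseteq\Phi(P^{12})$, and therefore
$$\Psi A\,\Psi(P^9)\subseteq\Omega .$$
Since $\Omega\subseteq\Psi(P^9)$, the endomorphism $\Psi A$ of $P^6$ preserves $\Omega$, so it acts on $C$. The displayed inclusion also shows that the product of any two such endomorphisms is zero on $C$. Thus the eight operators are $P$-linear, nilpotent, and commute with each other.

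Finally, $\sum x_i\Psi A_i$ and $\sum x_i\Psi A'_i$ are the two blocks of $\Psi\Phi$. They map $P^6$ into $\Omega$, so both equations of $R$ hold on $C$. ∎

**Lemma 2.2.** *The complex $T\otimes_RC$, namely $C^8\to C^4\to C$, is exact in the middle.*

*Proof.* Let $v_1,\dots,v_4\in P^6$ represent a cycle, so that $\sum x_iv_i\in\Omega$. Then there are $a,a'\in P^6$ with
$$\sum x_iv_i=\Psi\Phi(a,a')=\sum x_i(\Psi A_ia+\Psi A_i'a').$$
Because $x$ is a regular sequence on $P^6$, the tuple $(v_i-\Psi A_ia-\Psi A_i'a')_i$ is a Koszul boundary. So in $C^4$ the given cycle is a Koszul boundary plus $(y_i\bar a+z_i\bar a')_i$. Both terms lie in the image of $d_2\otimes C$. ∎

Put $N=\operatorname{Hom}_k(C,k)$. Then $F\otimes_RN$ is the $k$-dual of $T\otimes_RC$. Lemma 2.2 gives $\operatorname{Tor}_1(M,N)=0$, while
$$\operatorname{Tor}_2(M,N)\cong\operatorname{Hom}_k(C/(x)C,k)\cong k^6 .$$

### Both modules of finite projective dimension

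Since $R$ is Gorenstein, [AB] gives an exact sequence $0\to N\to N'\to V\to0$ with $\operatorname{pd}N'<\infty$ and $V$ maximal Cohen–Macaulay or zero. We have $H^0(x;V)=H^1(x;V)=0$. The argument that showed $F$ acyclic therefore gives $\operatorname{Tor}_{i}(M,V)=0$ for $i>0$. Hence $\operatorname{Tor}_i(M,N')\cong\operatorname{Tor}_i(M,N)$ for all $i>0$. This proves Theorem A. ∎

**Remark 2.3.** We have $\operatorname{depth}M=8$, and $\operatorname{ann}N$ is $\mathfrak m$-primary. So $\operatorname{ann}N$ contains a sequence $t$ of length $8$ that is regular on $R$ and on $M$. Then $F/tF$ resolves $M/tM$ over $R/(t)$, and its tensor product with $N$ is unchanged. Thus rigidity also fails over a complete intersection of dimension two. This is the least possible dimension, since modules of projective dimension at most one are trivially rigid.

## 3. From K-theory to modules of finite projective dimension

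Let $X=\operatorname{Spec}R$. For an open set $U\subseteq X$, let $K_0(U)$ be the Grothendieck group of perfect complexes on $U$. For a closed set $S$, call a module $G$ **null off $S$** if its restriction to $X\setminus S$ is perfect and has class $0$ in $K_0(X\setminus S)$. Two facts are immediate.

* **(N1)** If $R$ is regular at each point of $\operatorname{Supp}H\setminus S$ and $a$ is a nonzerodivisor on $H$, then $H/aH$ is null off $S$.
* **(N2)** If two terms of a short exact sequence are null off $S$, so is the third.

**Theorem 3.1.** *Let $R$ be Gorenstein. Let $S,Y\subseteq X$ be closed sets with*
$$S\cap Y=\{\mathfrak m\},\qquad \dim S<\dim R,\qquad \dim S+\dim Y\le\dim R.$$
*If $G$ is null off $S$, there is an exact sequence*
$$0\to L\to M\to G\to0$$
*with $\operatorname{pd}M<\infty$, $\dim L\le\dim S$ and $\operatorname{Supp}L\cap Y\subseteq\{\mathfrak m\}$.*

We first enlarge $S$. Put $h=\dim R-\dim S$, the height of the ideal of $S$. Choose $z_1,\dots,z_h$ in that ideal so that $z_{i+1}$ avoids

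* the minimal primes of $(z_1,\dots,z_i)$, and
* the generic points of $Y\cap V(z_1,\dots,z_i)$ other than $\mathfrak m$.

None of these primes lies in $S$, so prime avoidance applies. Then $z$ is a regular sequence, and $Z=V(z)$ satisfies
$$S\subseteq Z,\qquad \dim Z=\dim S,\qquad Z\cap Y=\{\mathfrak m\}.$$
It suffices to find an exact sequence as in the theorem with $L$ supported in $Z$.

We work in the derived category $D(R)$, graded homologically, so $P[i]$ is the module $P$ placed in degree $i$. Write $z^n=z_1^n,\dots,z_h^n$. Let $\mathcal P$ be the class of modules of finite projective dimension supported in $Z$.

Part (a) of the next lemma is the form of the strong reducers of [SS, KS] that we need. Part (b) is its dual.

**Lemma 3.2.**

(a) *Let $C$ be a bounded complex with finitely generated homology supported in $Z$. For each $i$ there are $P\in\mathcal P$ and a morphism $P[i]\to C$ that is surjective on $H_i$.*

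(b) *Let $F$ be a perfect complex with $H_i(F)$ supported in $Z$. There are $P\in\mathcal P$ and a morphism $F\to P[i]$ that is injective on $H_i$.*

*Proof.* (a) The Koszul complex on $z^n$ resolves $R/(z^n)$. The direct limit of the duals of these Koszul complexes is the augmented Čech complex $\check C(z)$. Since each localization $C_{z_j}$ is acyclic,
$$\varinjlim_n\operatorname{Hom}_{D(R)}\big(R/(z^n)[i],C\big)=H_i(\check C(z)\otimes C)=H_i(C),$$
the identification being evaluation at $1$. So each element of $H_i(C)$ is in the image of a morphism from some $R/(z^n)[i]$. Take the direct sum over a finite set of generators.

(b) Embed $H_i(F)$ in a finite direct sum of injective hulls $E(R/\mathfrak p)$ with $\mathfrak p\in Z$. By injectivity, each component of the embedding is induced by a morphism $\varphi:F\to E(R/\mathfrak p)[i]$.

Extend $z$ to a regular sequence $w$ in $\mathfrak p$ of length $\operatorname{ht}\mathfrak p$. Since $R_{\mathfrak p}$ is Gorenstein,
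$$E(R/\mathfrak p)\cong\varinjlim_n\,(R/(w^n))_{\mathfrak p}.$$
As $F$ is perfect, there are $n$ and $s\notin\mathfrak p$ such that $s\varphi$ factors through a morphism $\psi:F\to R/(w^n)[i]$. The element $s$ acts invertibly on $E(R/\mathfrak p)$, so $\ker H_i(\psi)\subseteq\ker H_i(\varphi)$. Each $R/(w^n)$ lies in $\mathcal P$. The morphisms $\psi$ are the components of the required map. ∎

*Proof of Theorem 3.1.* Put $U=X\setminus Z$.

**Step 1: a perfect approximation.** By [TT, Proposition 5.2.2(a)], a perfect complex on $U$ extends, up to isomorphism, to a perfect complex on $X$ if its class lies in the image of $K_0(X)$. Since $[G|_U]=0$, we obtain a perfect complex $F'$ on $X$ and an isomorphism $\alpha:F'|_U\to G|_U$.

The ideal $I_n=(z^n)$ is resolved by the positive-degree part of the Koszul complex. The direct limit of the duals of these resolutions is the Čech complex of the cover of $U$ by the sets $D(z_j)$. Hence
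$$\operatorname{Hom}_{D(U)}(F'|_U,G|_U)=\varinjlim_n\operatorname{Hom}_{D(R)}(I_n\otimes^{\mathbf L}F',G).$$
So $\alpha$ comes from a morphism $F\to G$, where $F=I_n\otimes^{\mathbf L}F'$ is perfect. Complete it to a triangle
$$C\to F\to G\to C[1].$$
The homology of $C$ is bounded, finitely generated and supported in $Z$.

**Step 2: removing negative homology.** Suppose the lowest nonzero homology of $C$ is in degree $i<0$. Take $P[i]\to C$ as in Lemma 3.2(a). Let $C_1$ be its cone, and let $F_1$ be the cone of the composite $P[i]\to F$. The octahedral axiom gives a triangle $C_1\to F_1\to G\to C_1[1]$. Here $F_1$ is perfect, $C_1$ is supported in $Z$, and $H_j(C_1)=0$ for $j\le i$.

After finitely many such replacements, $C$ has no negative homology. Then:

$(*)$ $F$ is perfect, $H_j(F)=0$ for $j<0$, and $F\to G$ is surjective on $H_0$ and an isomorphism on $U$.

**Step 3: removing positive homology.** Suppose the highest nonzero homology of $F$ is in degree $i>0$. It is supported in $Z$, so we may take $F\to P[i]$ as in Lemma 3.2(b). Complete it to a triangle $F_1\to F\to P[i]\to F_1[1]$. There is an exact sequence
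$$0\to H_i(F_1)\to H_i(F)\to P\to H_{i-1}(F_1)\to H_{i-1}(F)\to0,$$
and the other homology modules are unchanged. So $H_j(F_1)=0$ for $j\ge i$, and the composite $F_1\to G$ still satisfies $(*)$.

After finitely many such replacements, $F$ has homology only in degree $0$. Then $M=H_0(F)$ has finite projective dimension and maps onto $G$ with kernel supported in $Z$. ∎

## 4. Proof of Theorem B

Write $f_a=\sum_ix_iy_{i+a-1}$.

**The ring.** Suppose $\sum\lambda_a\,df_a=0$ at a geometric point $(x,y)$, with $\lambda\ne0$. The coefficients of the $dy_j$ say that
$$\Big(\sum\lambda_a\tau^{a-1}\Big)\Big(\sum x_i\tau^{i-1}\Big)=0$$
as a polynomial in $\tau$. Thus $x=0$. The coefficients of the $dx_i$ give the equations $\sum_a\lambda_ay_{i+a-1}=0$ for $1\le i\le n$. These are linearly independent, so they confine $y$ to a space of dimension $c-1$.

As $\lambda$ ranges over $\mathbb P^{c-1}$, we see that the Jacobian has rank $c$ outside a subset of $V(x)$ of dimension at most $2c-2$.

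Hence the affine scheme defined by the $f_a$ is smooth of dimension $2n-1$ away from $V(x)$. Also $\dim V(x)=n+c-1\le2n-1$. So $R$ is a complete intersection of dimension $2n-1$ and codimension $c$, and
$$\operatorname{Sing}R\subseteq V(x),\qquad\dim\operatorname{Sing}R\le2c-2 .$$
If $n\ge c+2$, the singular locus has codimension at least $5$. Then $R$ is factorial by Grothendieck's theorem that a local complete intersection which is factorial in codimension at most $3$ is factorial [Gr, XI, 3.14].

**Part (1).** We have $R/(y)=k[x]_{\rm loc}$, and its support meets $V(x)$ only at $\mathfrak m$. By (N1), $G=R/(y,x_1)$ is null off $\{\mathfrak m\}$.

Apply Theorem 3.1 with $S=Y=\{\mathfrak m\}$. It gives a module $M$ of finite projective dimension with support $V(y,x_1)$. Then $M\otimes R/(x)$ has finite length, and
$$\dim M+\dim R/(x)=(n-1)+(n+c-1)=\dim R+c-1 .$$

**Part (2).** Put $S=\operatorname{Sing}R$ and $Y=\operatorname{Supp}M$. Then $S\cap Y=\{\mathfrak m\}$ and
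$$\dim S+\dim Y\le(2c-2)+(n-1)\le\dim R .$$
By (N1), $R/(x,y_1)$ is null off $S$. Theorem 3.1 gives an exact sequence $0\to L\to N\to R/(x,y_1)\to0$ with $\operatorname{pd}N<\infty$ and $M\otimes N$ of finite length. Since $\dim L\le 2c-2\le n+c-2$, we have $\dim N=n+c-2$, as required.

**Sharpness.** Let $R'$ be a complete intersection of codimension $c$ containing a field. Let $M',N'$ be nonzero modules with $\operatorname{pd}M'<\infty$ and $M'\otimes N'$ of finite length. After completing, write $R'=Q/(g_1,\dots,g_c)$ with $Q$ a power series ring over a field.

The ring $R'$, and hence $M'$, has finite projective dimension over the hypersurface $Q/(g_1)$. Hochster's theorem [Ho] gives
$$\dim M'+\dim N'\le\dim Q/(g_1)=\dim R'+c-1.\qquad\blacksquare$$

Taking $n=c=2$ gives a counterexample to the dimension inequality in dimension three, which is the least possible over any ring [Ma]. Taking $c=3$ and $n=5$ gives one over a factorial complete intersection in which both modules have finite projective dimension.

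## 5. Proof of Theorem C

We need the following case of a theorem of Foxby [Fo], and include a proof.

**Lemma 5.1.** *Let $R$ be essentially of finite type over a field. Let $N$ have finite projective dimension and grade at least $2$. If $\dim L\le1$ and $L\otimes N$ has finite length, then $\chi(L,N)=0$.*

*Proof.* Let $F$ be a finite free resolution of $N$, with chosen bases. It is exact on the nonempty open set $V=X\setminus\operatorname{Supp}N$. So the alternating sum of its ranks is zero, which proves the lemma when $L$ has finite length.

The determinant of the based exact complex $F|_V$ is a unit $\delta\in\Gamma(V,\mathcal O_X)$, and its formation commutes with base change [KM]. Since $N$ has grade at least $2$, we have $\Gamma(V,\mathcal O_X)=R$. Thus $\delta$ is a unit of $R$.

By additivity we may assume that $L=R/\mathfrak p$ has dimension one. By the finite length case, we may replace $L$ by its normalization $A$, which is finite over $R$. For each maximal ideal $\mathfrak q$ of $A$, the complex $F\otimes A_{\mathfrak q}$ is a generically exact complex over a discrete valuation ring. It is therefore a direct sum of two-term complexes $A_{\mathfrak q}\to A_{\mathfrak q}$. Its Euler characteristic is, up to sign, the valuation of $\delta$, which is zero. ∎

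Now let $R$ be the ring of Theorem C. Its equations are distinct irreducible quadrics, so it is a complete intersection of dimension $4$.

A nontrivial linear combination of their differentials has the form $\sum c_i\,d(x_iy_i)$ with $\sum c_i=0$. At least two $c_i$ are nonzero, so at a singular point at least two of the pairs $(x_i,y_i)$ vanish. The equations then give
$$\operatorname{Sing}R\subseteq S_x\cup S_y,$$
where $S_x$ is the union of the three $x$-axes and $S_y$ is the union of the three $y$-axes. By Serre's criterion, $R$ is a normal domain.

The scheme $X$ contains the linear spaces
$$T=V(y),\qquad \Pi=\{x=(s,s,s),\ y=(t,t,t)\},\qquad \Pi'=\{x=(s,-s,s),\ y=(t,-t,t)\}.$$
Write $\mathcal O_T,\mathcal O_\Pi,\mathcal O_{\Pi'}$ for the corresponding quotients of $R$. Put
$$g=y_1-2y_2+y_3,\qquad q=x_1x_2-2x_1x_3+x_2x_3,\qquad D=R/(g,q).$$
On $\Pi'$ we have $g=4t$ and $q=-4s^2$. Since $\operatorname{char}k\ne2$,
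$$T\cup\Pi\subseteq V(g),\qquad V(g)\cap S_y=V(g,q)\cap\Pi'=\Pi\cap\Pi'=S_x\cap\Pi'=\{\mathfrak m\}.\tag{1}$$

**Step 1: the two planes are null.** Modulo $g$, write $(y_1,y_2,y_3)=(t-u,\,t,\,t+u)$. Then $D$ is the quotient of $k[x_1,x_2,x_3,t,u]_{\rm loc}$ by the $2\times2$ minors of
$$\begin{pmatrix}x_1-x_2&x_2-x_3&u\\ x_1&x_3&t\end{pmatrix}.$$
Indeed, these minors are $-q$ and the two equations of $R$.

With $J=(x_1-x_2,\,x_2-x_3)$, we get $D/uD=k[x,t]_{\rm loc}/(tJ,q)$. The ideal $J$ is prime, contains $q$, and does not contain $t$. Hence $(tJ,q):t=J$, and there is an exact sequence
$$0\to\mathcal O_\Pi\xrightarrow{\ t\ }D/uD\to\mathcal O_T/q\mathcal O_T\to0.\tag{2}$$

In particular $\dim D/uD=2$, so the ideal of minors has height $2$. By the Hilbert–Burch theorem, $D$ is Cohen–Macaulay of dimension $3$. It follows that $u$ is a nonzerodivisor on $D$.

Both $D$ and $\mathcal O_T$ are supported in $V(g)$, and $R$ is regular along $V(g)\setminus S_x$ by (1). Applying (N1) and (N2) to (2) shows that $\mathcal O_\Pi$ is null off $S_x$.

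Let $\epsilon=(1,-1,1)$. The involution $x_i\mapsto\epsilon_iy_i$, $y_i\mapsto\epsilon_ix_i$ of $R$ exchanges $\Pi$ with $\Pi'$ and $S_x$ with $S_y$. So $\mathcal O_{\Pi'}$ is null off $S_y$.

**Step 2: the modules.** Apply Theorem 3.1 to $\mathcal O_{\Pi'}$ with $S=S_y$ and $Y=V(g)$, which have dimensions $1$ and $3$. We obtain
$$0\to L'\to N\to\mathcal O_{\Pi'}\to0$$
with $\operatorname{pd}N<\infty$, $\dim L'\le1$ and $\operatorname{Supp}L'\cap V(g)\subseteq\{\mathfrak m\}$.

The sets $S_x$, $\Pi$ and $\operatorname{Supp}D$ lie in $V(g)$. By (1), each of them meets $\operatorname{Supp}N$ only at $\mathfrak m$. So we may apply Theorem 3.1 to $\mathcal O_\Pi$ with $S=S_x$ and $Y=\operatorname{Supp}N$. We obtain
$$0\to L\to M\to\mathcal O_\Pi\to0$$
with $\operatorname{pd}M<\infty$, $\dim L\le1$ and $\operatorname{Supp}L\cap\operatorname{Supp}N\subseteq\{\mathfrak m\}$.

Thus $\dim M=\dim N=2$, and $M\otimes N$ has finite length.

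**Step 3: the multiplicity.** The module $N$ has grade $2$, so $\chi(L,N)=0$ by Lemma 5.1. Since $D\otimes N$ has finite length and $u$ is a nonzerodivisor on $D$, we also have $\chi(D/uD,N)=0$. By (2),
$$\chi(M,N)=\chi(\mathcal O_\Pi,N)=-\chi(\mathcal O_T/q\mathcal O_T,\,N).\tag{3}$$

The modules $H_i=\operatorname{Tor}_i(\mathcal O_T,N)$ are supported on the line $T\cap\Pi'$. Let $\mathfrak p$ be its prime ideal. Then $R/\mathfrak p=k[s]_{\rm loc}$, and $q$ maps to $-4s^2$.

For any module $H$ supported in $V(\mathfrak p)$,
$$\ell(H/qH)-\ell(0:_Hq)=2\,\ell_{R_{\mathfrak p}}(H_{\mathfrak p}),$$
because both sides are additive and they agree on $R/\mathfrak p$ and on $k$. The long exact Tor sequence for multiplication by $q$ on $\mathcal O_T$ therefore gives
$$\chi(\mathcal O_T/q\mathcal O_T,\,N)=2\sum_i(-1)^i\ell_{R_{\mathfrak p}}\big((H_i)_{\mathfrak p}\big).$$

In $R_{\mathfrak p}$ all the $x_i$ are units, so $(y)R_{\mathfrak p}$ is generated by the nonzerodivisor $y_1$. Moreover $L'_{\mathfrak p}=0$, so $N_{\mathfrak p}=(\mathcal O_{\Pi'})_{\mathfrak p}$ is a discrete valuation ring with uniformizer $y_1$. Hence $(H_0)_{\mathfrak p}$ has length one, and $(H_i)_{\mathfrak p}=0$ for $i>0$.

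It follows that $\chi(\mathcal O_T/q\mathcal O_T,N)=2$, and (3) gives $\chi(M,N)=-2$. ∎
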